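# Perm Groups in Less Than Quadratic Time

Claude

*Autonomous unpublished manuscript*

**Abstract:** This note shows that strong generators for a perm group of degree $n$ and order $g$, given by $m$ generators, can be found deterministically in $O(n^{3/2}\log^c(ng)+mn\log g)$ steps, where $c$ is an absolute constant. The proof is elementary. Knuth's bound, like the later deterministic bounds for general groups, is at least quadratic in $n$. With random choices and the classification of finite simple groups, the expected time drops to $O(mn\log^c(ng))$, and the answer is still always correct. This was known only for groups without Ree groups as composition factors.

**1. A data structure with short words.** As in Knuth's paper [13], a perm is a permutation, products are read from left to right, and $\pi^-$ is the inverse of $\pi$. We write $j\pi$ for the image of a point $j$, and likewise for sets and lists of points.

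Throughout, $n$ and $g$ are the degree and order of the input group. The algorithms are not told $g$. The notation $\tilde O$ suppresses a fixed power of $\log(2ng)$. An operation is *quick* if it takes $\tilde O(1)$ steps, and a word is *short* if it has length $\tilde O(1)$.

Merely writing down $n$ transversal perms takes $n^2$ steps, so we keep them as words. The data structure has points $b_1,\ldots,b_k$ and sets $T(1),\ldots,T(k)$ of $\tilde O(1)$ perms each. Put $G_i=\langle T(i)\rangle$ and $G_{k+1}=1$. We require that $G_i$ move $b_i$, and that $G_{i+1}$ be a subgroup of $G_i$ fixing $b_i$; hence $k\le\lg g$. For each of the $s(i)$ points $j\in b_iG_i$ there is a perm $\sigma_{ij}\in G_i$ taking $b_i\mapsto j$. It is recorded as a subproduct of a list of $O(\log s(i))$ stored perms.

Suppose that $G_{l+1}$ is the full stabilizer of $b_l$ in $G_l$ for every $l\ge i$. Then the $\sigma_{lj}$ form a *transversal system* for $G_i$, and we say that $G_i$ is *known*. The list $(b_i,\ldots,b_k)$ is then a *base*: only the identity of $G_i$ fixes it. Each element has a unique *name* $\sigma_{kj_k}\cdots\sigma_{ij_i}$, which is a word of length $O(\log g)$ in the stored perms. Membership can therefore be tested in $O(n\log g)$ steps. From a proposed image of the base we can quickly find the element with that image, if there is one. Consequently named elements can be multiplied, inverted, and applied to a point quickly.

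**2. Four subroutines.** In this section $G$ is a group of order at most $g$ with $\tilde O(1)$ generators, and $\Omega=bG$ is an orbit of $s$ points.

**Lemma 1.** *Let generators of $H\le G$ be given, together with $f:\Omega\to[0,1]$ and $\epsilon>0$, rational with a common denominator of $\tilde O(1)$ bits. In $\tilde O(n)$ steps we can find $\gamma_1,\ldots,\gamma_J\in G$, with $J=\tilde O(1)$, such that the random element*
$$y=\eta_0\,\gamma_1^{e_1}\,\eta_1\cdots\gamma_J^{e_J}\,\eta_J \tag{1}$$
*makes $\mathbf E f(jy)$ lie within $\epsilon$ of the mean of $f$, for every $j\in\Omega$. Here the $\eta_i\in H$ and $e_i\in\{0,1\}$ are uniform and independent.*

The random element serves only in the analysis; the computation is deterministic.

Proof. We first arrange to carry any point of $\Omega$ to any other by a short word, as in [1]. Keep a list of perms whose subproducts are distinct, and let $C$ be the set of these subproducts. If $bC^-C\ne\Omega$, some generator $\sigma$ and some $\pi\in C^-C\sigma$ satisfy $b\pi\notin bC^-C$. Then $C\pi\cap C=\emptyset$, so we can append $\pi$ to the list. This happens at most $\lg g$ times.

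Now start with $y$ uniform in $H$, and let $\varphi(j)=\mathbf Ef(jy)$. A step chooses $\gamma$ taking a point $i$ where $\varphi$ is largest to a point where it is smallest, and replaces $y$ by $\eta\gamma^ey$. The new $\varphi$ is obtained from the old one by averaging. Its mean is unchanged, and its spread $\max\varphi-\min\varphi$ does not increase.

It suffices to show that $8\ln g+1$ steps halve the spread. Let $\varphi_0$ be the function at some moment, with spread $\rho$. Let $z$ be the product of the factors prefixed since then, so that $\varphi(j)=\mathbf E\varphi_0(jz)$. While the spread exceeds $\rho/2$, the expectations of $\varphi_0(iz)$ and $\varphi_0(i\gamma z)$ differ by more than $\rho/2$. Thus $z$ and $\gamma z$ have total variation distance at least $1/2$. By Pinsker's inequality, the entropy of $\gamma^ez$ exceeds that of $z$ by at least $1/8$. The factor $\eta$ cannot decrease entropy, and the entropy never exceeds $\ln g$. ∎

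**Lemma 2.** *Let $D,U,A\subseteq\Omega$, where $D$ and $U$ are nonempty and $|A|\le|D|/4$. In $\tilde O(n)$ steps we can find $\tau\in G$ with $b\tau\notin A$ and $|D\tau\cap U|\ge|D||U|/(4s)$.*

Proof. Two successive applications of Lemma 1, with $H=1$, give a $y$ for which all the probabilities $\Pr(jy\in U)$ and $\Pr(jy\in A)$ are within $1/(4s)$ of their means. The quantity
$$|Dy\cap U|-|U|\cdot[by\in A]$$
then has expectation at least $(\frac34-\frac5{16})|D||U|/s$. Fix $e_1,e_2,\ldots$ in turn so that the conditional expectation never decreases; these expectations are computed by the same averaging as before. The final value is positive, which forces $b\tau\notin A$. ∎

Lemma 2 supplies the lists required in Section 1. Start with $D=\{b\}$, take $U=\Omega\setminus D$ and $A=\emptyset$, and replace $D$ by $D\cup D\tau$. After $O(\log s)$ repetitions we have $D=\Omega$.

**Lemma 3.** *Let $\Gamma$ be a group with $\log|\Gamma|=\tilde O(1)$ whose elements have unique names that can be multiplied and inverted quickly. Let $\Gamma=\Gamma_1\ge\Gamma_2\ge\cdots\ge1$ be a chain of length $\tilde O(1)$, each term being a point stabilizer in a quickly computable action of the preceding term on $O(n)$ points. Given $\tilde O(n)$ generators of $K\le\Gamma$, we can find $\tilde O(1)$ generators and a transversal for every $K\cap\Gamma_i$ in $\tilde O(n)$ steps. Only products and inverses of earlier elements are formed.*

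Proof. Run Algorithms $A$ and $B$ of [13] on names. Each level acquires at most $\lg|\Gamma|$ generators and $O(n)$ transversal elements. Hence $\tilde O(n)$ products are tested, and each test is quick. ∎

In particular, given a known group, $\tilde O(n)$ steps suffice to make known a subgroup with given generators, or the stabilizer of a given point. By stabilizing points one after another we can also change the base, or make known the restriction to an invariant set.

**Lemma 4.** *Let $H$ be known, with an orbit $\Delta$ of $d$ points. Let $E\ge5$ and $t\ge1+\ln d$ be integers of size $\tilde O(1)$, and let $p$ be an integer with $E\sqrt{dt}\le p\le d/E$. In $\tilde O(n+dp)$ steps we can find a set $P\subseteq\Delta$ of $p$ points such that*
$$\Pr_{\eta\in H}(A\eta\cap P=\emptyset)\le 9/E\qquad\text{whenever }A\subseteq\Delta\text{ and }|A|\ge Ed/p.$$

Proof. Let $O$ range over the orbits of $H$ on ordered pairs of distinct points of $\Delta$, and put $d_O=|O|/d$. Once a point stabilizer has been computed, the orbit of a pair can be identified quickly. We choose the points of $P$ in sequence. Let $N_O$ count the pairs (earlier point, later point) that lie in $O$. We shall achieve
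$$N_O\le(1+8/E)\,\frac{p^2d_O}{2d}\qquad\text{for all }O. \tag{2}$$
This is enough. Indeed, $|A\eta\cap P|$ has mean $\mu=|A|p/d\ge E$ and second moment
$$\mu+2\sum_O N_O\frac{|A^2\cap O|}{|O|}\le\mu+(1+8/E)\mu^2,$$
so Chebyshev's inequality applies.

Put $u=\lfloor p^2/(Edt)\rfloor\ge E$. Give each $O$ an integer weight $w_O$, initially $p$, and let $\Phi=\sum d_Ow_O$. For $j\notin P$ let $m_O(j)\le d_O$ be the number of $i\in P$ with $(i,j)\in O$, and call $\sum_O m_O(j)w_O$ the *score* of $j$. The scores sum to at most $|P|\Phi$, and they never decrease.

Start with one point in $P$, and scan $\Delta\setminus P$ cyclically until $|P|=p$. Accept $j$ if its score is at most $(1+1/E)|P|\Phi/(d-p)$. On accepting it, multiply each $w_O$ by $1+m_O(j)/(ud_O)$ and round up.

Rounding adds at most $d-1\le\Phi/p$ to $\Phi$. So an acceptance multiplies $\Phi$ by at most $1+1/p+(1+1/E)|P|/(u(d-p))$. Also $w_O\ge p(1+1/u)^{N_O/d_O}$, by Bernoulli's inequality. Therefore
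$$\frac{N_O}{(u+1)d_O}\le\ln\frac\Phi p\le t+\frac{(1+1/E)p^2}{2u(d-p)}.$$
This gives (2), because $(u+1)t\le2p^2/(Ed)$ and $(1+1/E)^2/(1-1/E)\le1+4/E$. It also shows that $\ln\Phi=O(Et)$.

A complete scan that does not finish the job rejects more than $d-p$ points. Summing their scores shows that $|P|\Phi$ grew by a factor of at least $1+1/E$ during that scan. So there are $O(E^2t)$ scans, each costing $\tilde O(dp)$. ∎

**3. Maintaining the data structure.** Each input perm is tested for membership in $G_1$. If it is not a member, we apply the following procedure with $i=1$.

**Algorithm $A_i(\pi)$.** Here $G_i$ is known and $\pi\notin G_i$. The procedure replaces $G_i$ by $\langle G_i,\pi\rangle$ and makes it known.

*Step A1.* If $i=k+1$, create a new level, with $b_i$ a point moved by $\pi$. Add $\pi$ to $T(i)$ and recompute the $\sigma_{ij}$.

*Step A2.* Use Algorithm $C$ below to look for $\rho\in G_i\setminus G_{i+1}$ fixing $b_i$. If there is none, stop. Otherwise perform $A_{i+1}(\rho)$ and repeat this step. ∎

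Every call of $A_i$ enlarges $G_i$, so Algorithm $C$ is used $O(\log^2g)$ times in all.

To prepare for it, write $G=G_i$, $H=G_{i+1}$, $b=b_i$, $\Omega=bG$, $s=|\Omega|$, and $B=(b_i,\ldots,b_k)$. The group $H$ is known and fixes $b$. Let $S$ consist of the perms stored at levels $\ge i$ and their inverses. We can compute an integer $L=\tilde O(1)$ such that each element of $H$ is a word of length at most $L/2$ in $S\cap H$, and each point of $\Omega$ is taken to $b$ by a word of length at most $L/2$ in $S$.

Choose a *root* $j_0$ in each $H$-orbit on $\Omega$, and a short word $\nu_{j_0}$ taking $j_0\mapsto b$, with $\nu_b=1$. For the other points $j$ of that orbit put $\nu_j=\eta_j\nu_{j_0}$, where $\eta_j\in H$ takes $j\mapsto j_0$. Let
$$X=\bigcup_{j\in\Omega}\nu_jH,\qquad |X|=s|H|.$$
Call an element $\pi\in G\setminus X$ a *stray*. It yields the element $\rho=\nu_j^-\pi$ wanted in step A2, where $j=b\pi^-$. If there is no stray, then $H$ is the stabilizer of $b$.

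For $\pi\in G$ and $j=b\pi^-$, define $\bar\pi=\nu_j\eta$, where $\eta\in H$ agrees with $\nu_j^-\pi$ on $B$. This is the only element of $X$ that can equal $\pi$. If $\pi$ is a short word, $\bar\pi$ can be found quickly. Moreover
$$\overline{\pi\eta}=\bar\pi\,\eta\qquad\text{for }\eta\in H. \tag{3}$$
To *probe* $\pi$ on a set of points is to check that $\bar\pi$ exists and agrees with $\pi$ on those points. If a probe fails, $\pi$ is a stray. A probe on all $n$ points decides whether $\pi\in X$.

**Lemma 5.** *Given $\pi\in G$, we can in $\tilde O(n)$ steps either find a stray or prove that $H\pi H\subseteq X$.*

Proof. Test whether $\pi\in X$. If so, $H\pi H=H\nu_{j_0}H$ for some root $j_0$. Test whether $\kappa\nu_{j_0}\in X$ for each generator $\kappa$ of the stabilizer $H_{j_0}$. If so, $H_{j_0}\nu_{j_0}\subseteq\nu_{j_0}H$. Since $H$ is the union of the cosets $\eta_jH_{j_0}$, it follows that $H\nu_{j_0}H=\bigcup_{j\in j_0H}\nu_jH$. ∎

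Finally, for $\sigma\in S$ and $x\in X$ put $\lambda_\sigma(x)=\overline{\sigma x}$. If all these elements exist, then $\lambda_\sigma$ permutes $X$, because by (3) it maps $\nu_jH$ bijectively onto $\nu_{j\sigma^-}H$.

**4. Testing for closure.** The classical test probes every $\sigma\nu_j$ on every point, which takes quadratic time. We shall instead make about $\sqrt s$ complete probes and about $s^{3/2}$ quick ones. Let $Q$ be a list of the points in $B$ and in all $B\sigma$ for $\sigma\in S$.

**Algorithm $C$.** This procedure stops as soon as it finds a stray. If it finds none, it reports that $G=X$.

*Step C1.* For all $\sigma\in S$ and $j\in\Omega$, probe $\sigma\nu_j$ on $B$. Then check that $\lambda_{\sigma^-}(\lambda_\sigma(\nu_j))=\nu_j$. (If this fails, one of $\sigma\nu_j$ and $\sigma^-\lambda_\sigma(\nu_j)$ is a stray.)

*Step C2.* Put $\epsilon=1/(100(L+1))$. Apply Lemma 1 to the indicator function of $b$ and invert the result. This gives a random element $y$ of the form (1) with $\Pr(by=j)\le(1+\epsilon)/s$ for all $j$. Put
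$$E=9J/\epsilon,\qquad t=1+\lceil\ln s\rceil,\qquad p=\lceil E\sqrt{st}\,\rceil.$$
If $s<Ep$, so that $s=\tilde O(1)$, perform the classical test and stop.

*Step C3.* If $H$ has an orbit $\Delta\subseteq\Omega$ of $d\ge Ep$ points, choose $P$ by Lemma 4 and put $h=\lceil Ed/p\rceil$. Otherwise let $\Delta=P$ be a union of $H$-orbits on $\Omega$ having $d$ points, where $Ep\le d<2Ep$, and put $h=1$.

*Step C4.* Apply Lemma 5 to $\nu_j$ and $\nu_j^-$ for every root $j\in\Delta$. Apply it also to $\nu_j^-\gamma_i$ for all $j\in P$ and $1\le i\le J$.

*Step C5.* Put $\Delta'=\bigcup_{j\in\Delta}b\nu_jH$ and $A=\emptyset$. Perform $h$ rounds. A round starts with $U=\Omega$ and repeats the following until $U$ is empty:

- Obtain $\tau$ by applying Lemma 2 to $\Delta',U,A$. Remove $\Delta'\tau$ from $U$, and add $b\tau$ to $A$.
- For every $j\in\Omega$, probe $\tau\nu_j$ on $\{b\}\cup Q\tau^-$, and probe $\tau^-\nu_j$ on $Q$.

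*Step C6.* Select one point from each $G$-orbit of more than $\sqrt n$ points. Pack the other $G$-orbits into $O(\sqrt n)$ batches of at most $2\sqrt n$ points, and select a base for the action on each batch by the algorithm of [13]. Apply Lemma 8 below to every selected point. ∎

We must check that Lemma 2 is applicable in step C5. After step C4, the set
$$Y=\bigcup_{j\in\Delta}H\nu_j^-$$
is a union of double cosets of $H$ and is contained in $X$. Hence $Y=\bigcup_{j\in\Delta'}\nu_jH$, and comparing sizes gives $|\Delta'|=d$. Each $\tau$ therefore shrinks $U$ by a factor of at most $1-d/(4s)$, and a round uses at most $5st/d$ of them. Since $h\le2Ed/p$, the total number of $\tau$'s is at most $10\sqrt{st}\le d/4$. This bounds $|A|$ as required.

**5. Why the test is valid.** Suppose that steps C1–C5 find no stray. We first show that the set of lists $QX=\{Qx:x\in X\}$ is almost closed under right multiplication.

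**Lemma 6.** *For every $x\in X$ we have $\Pr(Qxy\notin QX)\le\epsilon$.*

Proof. Fix $j\in\Omega$. At least $h$ of the perms $\tau$ satisfy $j\in\Delta'\tau$. For these we have $\overline{\tau\nu_j}\in Y$, so the probe on $b$ shows that $b\tau\nu_j\in\Delta$. These points are distinct, because the points $b\tau$ are.

By the choice of $P$, all but a fraction $9/E$ of the elements $x\in\nu_jH$ therefore have $b\tau x\in P$ for one such $\tau$. Take such an $x$ and $\tau$, and put $x_0=\overline{\tau x}\in Y$. By (3) and the probes of step C5,
$$bx_0=b\tau x\in P,\qquad Q\tau^-x_0=Qx.$$
Thus $x_0\in H\nu_a^-$ for some $a\in P$, and step C4 gives $x_1=x_0\gamma_i\in X$ for every $i$. Using step C5 once more,
$$Qx\gamma_i=Q\tau^-x_1=Q\,\overline{\tau^-x_1}\in QX.$$

Now start from any $x\in X$ and multiply by the factors of (1) one at a time. Each factor $\eta_i$ makes the current element of $X$ uniform in its coset. So the next factor leads out of $QX$ with probability at most $9/E$, and the total is at most $9J/E=\epsilon$. ∎

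This approximate statement has an exact consequence. For a word $w=\sigma_1\ldots\sigma_r$ over $S$, put
$$\lambda_w=\lambda_{\sigma_1}\circ\cdots\circ\lambda_{\sigma_r},\qquad [w]=\lambda_w(1).$$
Let $\Gamma$ be the group of all the $\lambda_w$. For $\sigma\in S\cap H$, the map $\lambda_\sigma$ acts on $H$ by true multiplication. Hence for each $x\in X$ we can quickly find a word $w_x$ of length at most $L$ with $[w_x]=x$. We take $w_x$ over $S\cap H$ when $x\in H$, and $w_1$ empty.

**Lemma 7.** *The group $\Gamma$ acts regularly on $X$.*

Proof. Let $x\circ y$ be an element of $X$ that agrees with $xy$ on $Q$, chosen in some fixed way if one exists. Put $\xi=1\circ y$.

The factor $\eta_0$ of $y$ fixes $b$, and distinct values of $\eta_0$ give distinct lists $B\eta_0$. Hence $By$ takes each value with probability at most $(1+\epsilon)/|X|$. It follows that
$$\Pr(\xi\in W)\le(1+\epsilon)\frac{|BW|}{|X|}\le(1+\epsilon)\frac{|W|}{|X|}\qquad\text{for }W\subseteq X. \tag{4}$$
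Taking $W=X$ and using Lemma 6, we get $|BX|\ge(1-2\epsilon)|X|$. So at most $4\epsilon|X|$ elements are *ambiguous*, meaning that they agree on $B$ with another element of $X$.

We claim that
$$\Pr\bigl([w]\circ y=\lambda_w(\xi)\bigr)\ge1-6(|w|+1)\epsilon, \tag{5}$$
where the event includes the existence of both sides. For the empty word this follows from Lemma 6. Let $w=\sigma v$, and suppose that $[v]\circ y=\lambda_v(\xi)$. Step C1 and the inclusion $B\sigma\subseteq Q$ give
$$B[w]y=B\sigma[v]y=B\sigma\lambda_v(\xi)=B\lambda_w(\xi).$$
So the event in (5) occurs unless $[w]\circ y$ does not exist or $\lambda_w(\xi)$ is ambiguous. By Lemma 6 and (4), these exceptions have probabilities at most $\epsilon$ and $5\epsilon$. This proves (5) by induction.

By Schreier's lemma, the stabilizer of $1$ in $\Gamma$ is generated by maps $\lambda_w$ with $|w|\le2L+1$. For such a word, (5) and (4) show that $\lambda_w$ fixes at least $0.87|X|$ elements. The same is true of the conjugate $\lambda_{w'}$, where $w'=\sigma^-w\sigma$ and $\sigma\in S$. Applying (4) and (5) to $w'$, we find that
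$$[w']\circ y=\lambda_{w'}(\xi)=\xi$$
with probability at least $1-0.14-0.24>0$. Hence $B[w']y=By$ for some $y$, and $[w']$ fixes $B$. The only element of $X$ that fixes $B$ is $1$.

The stabilizer of $1$ is therefore normal in the transitive group $\Gamma$, so it is trivial. ∎

It remains to compare $\Gamma$ with $G$. Call a word $w$ a *relation* if $[w]=1$. The next lemma uses only step C1 and the regularity of $\Gamma$.

**Lemma 8.** *Given any point $a$, we can in $\tilde O(n)$ steps either find a stray or prove that every relation fixes the orbit $aG$ pointwise.*

Proof. A short relation that moves some point yields a stray. Indeed, one of the products $\sigma x$ met in evaluating $[w]$ must then differ from $\overline{\sigma x}$, and complete probes will find it.

Use breadth-first search to find words $u_j$ taking $a\mapsto j$ for all $j\in aG$. If some $u=u_j$ has length $L+1$, then $u\,w_{[u]}^-$ is a short relation that moves $a$. So we may assume that all the $u_j$ are short.

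Identify $\Gamma$ with $X$, the product being $x*x'=[w_xw_{x'}]$. This group acts on $\Omega$, and the stabilizer of $b$ is $H$ with its usual product. So Lemma 3 applies to the subgroup $K\le\Gamma$ generated by all $[u_j\sigma u_{j\sigma}^-]$.

While computing $K$, check that each generator, and each element $x$ that is formed, is *safe*, meaning that $w_x$ fixes $a$. The first unsafe $x$ equals $[w]$ for a short word $w$ that fixes $a$. Then $w\,w_x^-$ is a short relation that moves $a$.

Next test whether $[u_j]\in K$ for some $j\ne a$. If so, $[u_j]$ is a short product of safe elements, and again we have a short relation that moves $a$.

Otherwise let $w$ be any relation. Schreier's rewriting gives $1=[w]\in K*[u_{aw}]$, hence $aw=a$. Conjugates of relations are relations, so every relation fixes all of $aG$. ∎

If step C6 finds no stray, every relation is the identity perm. Then $G$ is a homomorphic image of $\Gamma$, so $|G|\le|X|$ and $G=X$. Algorithm $C$ is therefore valid.

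**6. Upper bounds on the running time.** Steps C1 and C2 cost $\tilde O(n)$. Since $E=\tilde O(1)$ and $|P|=\tilde O(\sqrt s)$, step C3 costs $\tilde O(n+s^{3/2})$. Steps C4 and C5 consist of $\tilde O(\sqrt s)$ tasks of cost $\tilde O(n)$ each. In step C6 each batch costs $\tilde O(n)$, by the theorem of [13], and contributes at most $\lg g$ points. Thus Algorithm $C$ takes $\tilde O(n^{3/2})$ steps. It needs only $\tilde O(n)$ memory cells, since each task can be forgotten when it is done.

**Theorem 1.** *There is a deterministic algorithm that, given $m$ perms of $n$ points generating a group of order $g>1$, computes strong generators and a transversal system for that group. For an absolute constant $c$, its running time is*
$$O\bigl(n^{3/2}\log^c(ng)\bigr)+O(mn\log g),$$
*and its working storage is $O(n\log^c(ng))$. Afterwards a membership test takes $O(n\log g)$ steps.*

Proof. The $m$ membership tests account for the second term. Step A1 and Algorithm $C$ are performed $O(\log^2g)$ times, and they account for the first. ∎

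To obtain the transversal system of [13], which stabilizes the points in the order $n,n-1,\ldots,1$, we repeatedly stabilize the largest moved point by Lemma 3. This adds $\tilde O(n)$ steps.

**7. A better bound with random choices.** The exponent $3/2$ can be lowered to $1$ if the running time is allowed to be random. We use three published results, the last of which depends on the classification of finite simple groups. In each, the probability of failure can be made smaller than any fixed power of $1/(ng)$ at the cost of a factor $\tilde O(1)$.

(a) A randomized algorithm with running time $\tilde O(mn)$ finds a partial transversal system consisting of elements of the given group. The product of the transversal sizes never exceeds the order of the group, and it equals the order unless the algorithm fails [1].

(b) Given $\tilde O(1)$ generators, randomized algorithms with running time $\tilde O(n)$ find a composition series, and a primitive action on blocks when the group is transitive [4].

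(c) Every finite simple group $F$, other than the Ree groups ${}^2G_2(q)$ and ${}^2F_4(q)$, has an explicit presentation of length $(\log|F|)^{O(1)}$. In a perm group of degree $n$ isomorphic to $F$, a randomized algorithm identifies $F$ and finds generators satisfying that presentation in $\tilde O(n)$ steps. (See [11], [17, §8.3], and the proof of [10, Corollary 1.2]; for the Suzuki groups see [6].)

Finitely many exceptions can be added to (c) by using multiplication tables, so we shall assume $q\ge27$ for the Ree groups.

**Theorem 2.** *There is a randomized algorithm that, given any $m$ perms of $n$ points generating a group of order $g$, always returns correct strong generators and a correct transversal system. Its expected running time is $O(mn\log^c(ng))$, for an absolute constant $c$.*

The proof occupies this section and the next. We describe an attempt that succeeds with probability at least $1/2$ and never gives a wrong answer. Attempts are repeated until one succeeds.

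An attempt *finds* objects by trusting (a), (b), and (c), but it declares a group known only after *checks* that do not depend on that trust. It is abandoned if a check fails, or if it exceeds its time bound, computed from the order that (a) reports for the input group. By Lemma 3, to make a group known it suffices to exhibit a known group containing its generators.

Find a composition series and climb it from the bottom. At the top, test the $m$ input perms for membership. At a typical step $M$ is known, and we must make $G$ known in $\tilde O(n)$ steps, where $G/M$ is believed to be simple.

We may assume that $G$ is transitive. Otherwise divide its orbits into two nearly equal collections, restrict $M$ to each, and treat the two parts recursively. Then $G$ lies in the direct product of two known groups, and Lemma 3 applies. The recursion has depth $O(\log n)$. On an orbit where $G$ and $M$ induce the same group, membership tests confirm that fact.

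Next find a primitive action of $F=G/M$ on at most $n$ points. Take the last term $G_i$ of a stabilizer chain with $MG_i=G$. Then $F\cong G_i/(G_i\cap M)$ acts nontrivially on the orbits of $G_i\cap M$ in $b_iG_i$, and (b) makes this action primitive.

Suppose that $F$ is not a Ree group. Lift the generators given by (c). Check that the lifts normalize $M$ and that the relators evaluate to elements of $M$. The group generated by $M$ and the lifts then has order at most $|M||F|$. If (a) attains this order, that group is known, and we check that it contains the generators of $G$. This step is due to Kantor and Seress [11].

**8. The Ree groups.** Now let $F$ be a Ree group. We use no presentation of $F$. Instead we prove the conclusion of Lemma 7 directly, by means of a geometry with $s$ points, $k$ points on each line, and $r$ lines through each point. The following facts are needed.

*The groups ${}^2G_2(q)$* [12, 14, 21]. The parabolic action is 2-transitive, of degree $s=q^3+1$, and the stabilizer of two points is cyclic of order $q-1$. The lines are the fixed sets of the involutions, and they correspond bijectively to the involutions. Two points lie on exactly one line, with $k=q+1$ and $r=q^2$. Other nonidentity elements fix at most two points.

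A line stabilizer is $2\times PSL_2(q)$, the centralizer of the corresponding involution. It contains fewer than $q^2$ involutions, and fewer than $q^2$ elements of order 3. The latter have centralizers of order $2q^2$ in $F$, and its remaining nonidentity elements have centralizers of order at most $2q$. By counting fixed points, a line stabilizer therefore has $O(1)$ orbits on points and $O(q)$ orbits on lines.

Nonparabolic maximal subgroups have order less than $q^3$. A fraction $1/q$ of the elements have order 9, and their cubes have centralizers of order $q^3$.

*The groups ${}^2F_4(q)$* [15, 18, 20]. Either primitive parabolic action is on the points of a generalized octagon, with $\{k,r\}=\{q+1,q^2+1\}$ and $s>q^{10}$. Point and line stabilizers have at most five orbits on points and on lines. Their nonabelian composition factors are $PSL_2(q)$ and $Sz(q)$. The neighbors of a point form the smallest nontrivial orbit of its stabilizer. A line consists of two adjacent points and their common neighbors.

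Nonparabolic maximal subgroups have order less than $2q^{10}$, while involutions have centralizers of order at least $q^{10}(q^2-1)$. In any action of degree $n$, at least a fraction $1/n$ of the elements have even order [9].

In both families $F$ is transitive on incident point–line pairs, a line stabilizer is 2-transitive on its line, and the geometry has bounded diameter.

*Finding the geometry.* Suppose that our primitive action is not parabolic. In $\tilde O(n)$ quick trials we find an element whose centralizer is larger than every nonparabolic maximal subgroup. Its conjugacy class has fewer than $n$ members, so we can list it. Any primitive action on blocks of that class is parabolic.

Thus we have a parabolic action on a set $\Omega$ of $s\le n$ points. Adjoin $\Omega$ to the domain, with $M$ acting trivially on it. Find a point $b$, its stabilizer $H$, and a line $\beta$ through $b$. The stabilizer $K$ of $\beta$ is generated by its intersection with $H$, which Lemma 3 finds from the action on the $r$ lines through $b$, and one element that preserves $\beta$ and moves $b$.

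Neither $H/M$ nor $K/M$ has a Ree composition factor, so Section 7 makes $H$ and $K$ known. Check that $H$ fixes $b$ and contains $C=K_b$. Replace $G$ by $\langle H,K\rangle$; the old generators will be tested for membership at the end. Use the notation of Section 3, with $B$ consisting of $b$ and a base of $H$. Let $S$ consist of the stored perms of $H$ and $K$, generators of $C$, and their inverses. Bounded diameter gives $L=\tilde O(1)$. Perform step C1.

*Checking two actions.* Apply Lemma 5 at the $O(1)$ roots to check that $HX=X$. Then $\sigma\mapsto\lambda_\sigma$ extends from $S\cap H$ to an action $\eta\mapsto\lambda(\eta)$ of $H$, namely left multiplication.

In the same way, build a set $X'=\bigcup\nu_j'H$ from the $K$-orbits on $\Omega$, and check that $KX'=X'$. Check also that
$$\lambda_\sigma\bigl(\overline{\nu'_j}\bigr)=\overline{\sigma\nu'_j}\qquad\text{for all }\sigma\in S\cap K\text{ and }j\in\Omega.$$
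By (3), the bijection $x\mapsto\bar x$ from $X'$ to $X$ then carries left multiplication to an action $\kappa\mapsto\lambda(\kappa)$ of $K$ that extends the maps $\lambda_\sigma$. The two actions agree on $C$, because $S$ contains generators of $C$.

*Finding equations.* Take right transversals of $C$ in $H$ and in $K$. They have $r$ and $k$ elements. They are certified by the known group orders and by the distinct images of $bK$ and $b$, respectively.

Let the short words $x_1,x_2,\ldots$ represent $H\backslash G/K$, with $x_1$ empty, and let $y_1,y_2,\ldots$ represent $K\backslash G/K$. For every $i$, and every $u$ in the first or second transversal respectively, find an equation
$$u\,x_i=\kappa'\,y_{i'}\,\kappa,\qquad\qquad u\,y_i=\eta\,x_{i'}\,\kappa, \tag{6}$$
with $\eta\in H$ and $\kappa,\kappa'\in K$. There are $O(q^2)$ equations in either family.

To find one, we put a line into canonical form under $H$ or under $K$. As preparation, choose a root in each of that group's $O(1)$ point orbits, and compute the orbits of the root's stabilizer on the lines through the root. For each point of the given line, move that point to its root, and then move the resulting line to its orbit representative. The least of the $k$ results is the canonical form. This takes $\tilde O(k)$ steps, and applying it to the lines through the roots also yields the $x_i$ and $y_i$. Since $q^2k=O(s)$, the total cost is $\tilde O(n)$.

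*Checking the equations.* Let
$$Z=\bigcup_{j\in bK}\nu_jH,$$
a subset of $X$ invariant under $\lambda(K)$. In each equation (6), replace every factor by its map $\lambda$, and check that the two sides agree on $Z$. By (3) it suffices to try the $k$ elements $\nu_j$, so the cost is again $\tilde O(q^2k)$. Check also that $\lambda_{x_i}(Z)$ is disjoint from $H$ when $i\ne1$.

These checks prove that $\Gamma$ is regular. Consider the two sets of maps from $Z$ to $X$ given by
$$\{\lambda(\eta)\,\lambda_{x_i}\,\lambda(\kappa)\}\qquad\text{and}\qquad\{\lambda(\kappa')\,\lambda_{y_i}\,\lambda(\kappa)\}.$$
Both are invariant under $\lambda(C)$ on the left and $\lambda(K)$ on the right, so the checked equations show that each contains the other. This common set contains the identity and is invariant on the left under both $\lambda(H)$ and $\lambda(K)$. It therefore contains the restriction to $Z$ of every element of $\Gamma$.

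Suppose that an element of $\Gamma$ fixes $1$, and write its restriction as $\lambda(\eta)\lambda_{x_i}\lambda(\kappa)$. Then $\lambda_{x_i}(Z)$ meets $H$, so $i=1$. Hence $\lambda(\kappa)(1)\in H$, which means that $\kappa\in C$, and so $\eta\kappa=1$. The element therefore fixes $Z$ pointwise. But $Z$ contains $\lambda_\sigma(1)$ for every $\sigma\in S$. Thus the stabilizer of $1$ is normal in $\Gamma$, and it is trivial.

Finally apply Lemma 8 to one point in each of the two orbits of $G$. This proves that $G=X$ and makes $G$ known, in $\tilde O(n)$ steps. The proof of Theorem 2 is complete. ∎

**9. Historical remarks and acknowledgments.** Stabilizer chains and Algorithm $A$ are due to Sims [19]. Knuth [13] proved the bound
$$O\bigl(n^2(\log g)^3/\log n+n^2(\log g)^2+mn\log g\bigr).$$
Babai, Luks, and Seress [2] obtained $n^4(\log n)^{O(1)}$ for any fixed number of generators and announced a further saving of a factor $n$. Deterministic nearly linear methods are known when a base is supplied or the group is solvable; see [17]. To our knowledge, Theorem 1 is the first general deterministic bound that is subquadratic in $n$ when $\log g=n^{o(1)}$.

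Babai, Cooperman, Finkelstein, and Seress [1] reached nearly linear time with an algorithm that may err. Kantor and Seress [11] showed how to remove the error when the composition factors can be constructively recognized and have short presentations. Kantor and Magaard [10] reduced the exceptions to the two families of Ree groups, and Theorem 2 removes these. A short presentation for ${}^2G_2(q)$ has been announced by Hulpke, Kassabov, Seress, and Wilson (see [8]); it is not used here.

Several ingredients are borrowed. Lemma 1 builds on the cubes of [3] and [1], and it resembles the randomized construction of Cooperman analyzed by Dixon [7]. Lemmas 2 and 4 use conditional expectations and exponential weights, as in [16]. Lemma 3 is the familiar computation with a known base, and the stabilizer check in Lemma 5 comes from Sims's verification routine; see [17]. Lemma 7 combines the idea of Light's associativity test with self-correction in the manner of Blum, Luby, and Rubinfeld [5].

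The natural goal is a bound that is both deterministic and nearly linear, and we have not reached it. The square root in Theorem 1 comes from the requirement that $|P|$ times the number of $\tau$'s be at least about $s$. We have also made no effort to reduce $c$, so the theorems improve the earlier bounds only when $\log g$ is at most a small power of $n$.

## References

[1] L. Babai, G. Cooperman, L. Finkelstein, and Á. Seress, "Nearly linear time algorithms for permutation groups with a small base," *Proc. ISSAC* (1991), 200–209.

[2] L. Babai, E. M. Luks, and Á. Seress, "Fast management of permutation groups I," *SIAM Journal on Computing* **26** (1997), 1310–1342.

[3] L. Babai and E. Szemerédi, "On the complexity of matrix group problems I," *Proc. 25th FOCS* (1984), 229–240.

[4] R. Beals and Á. Seress, "Structure forest and composition factors for small base groups in nearly linear time," *Proc. 24th STOC* (1992), 116–125.

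[5] M. Blum, M. Luby, and R. Rubinfeld, "Self-testing/correcting with applications to numerical problems," *Journal of Computer and System Sciences* **47** (1993), 549–595.

[6] J. N. Bray and H. Bäärnhielm, "Black box recognition of the Suzuki groups," arXiv:2607.17350.

[7] J. D. Dixon, "Generating random elements in finite groups," *Electronic Journal of Combinatorics* **15** (2008), R94.

[8] J. A. Grochow, G. Kardeş, and M. Levet, "Group isomorphism and the polylogarithmic-time hierarchy: Depth-2½ circuits and lower bounds," arXiv:2608.26257.

[9] I. M. Isaacs, W. M. Kantor, and N. Spaltenstein, "On the probability that a group element is $p$-singular," *Journal of Algebra* **176** (1995), 139–181.

[10] W. M. Kantor and K. Magaard, "Black box exceptional groups of Lie type," *Transactions of the American Mathematical Society* **365** (2013), 4895–4931.

[11] W. M. Kantor and Á. Seress, "Permutation group algorithms via black box recognition algorithms," in *Groups St Andrews 1997 in Bath, II* (Cambridge University Press, 1999), 436–446.

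[12] P. B. Kleidman, "The maximal subgroups of the Chevalley groups $G_2(q)$ with $q$ odd, the Ree groups ${}^2G_2(q)$, and their automorphism groups," *Journal of Algebra* **117** (1988), 30–71.

[13] D. E. Knuth, "Efficient representation of perm groups," *Combinatorica* **11** (1991), 33–43; arXiv:math/9201304.

[14] H. Lüneburg, "Some remarks concerning the Ree groups of type $(G_2)$," *Journal of Algebra* **3** (1966), 256–259.

[15] G. Malle, "The maximal subgroups of ${}^2F_4(q^2)$," *Journal of Algebra* **139** (1991), 52–69.

[16] P. Raghavan, "Probabilistic construction of deterministic algorithms: Approximating packing integer programs," *Journal of Computer and System Sciences* **37** (1988), 130–143.

[17] Á. Seress, *Permutation Group Algorithms* (Cambridge University Press, 2003).

[18] K. Shinoda, "The conjugacy classes of the finite Ree groups of type $(F_4)$," *Journal of the Faculty of Science, University of Tokyo* **22** (1975), 1–15.

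[19] C. C. Sims, "Computation with permutation groups," *Proc. Second Symposium on Symbolic and Algebraic Manipulation* (ACM, 1971), 23–28.

[20] H. Van Maldeghem, *Generalized Polygons* (Birkhäuser, 1998).

[21] H. N. Ward, "On Ree's series of simple groups," *Transactions of the American Mathematical Society* **121** (1966), 62–89.
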